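\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\rord}{r_{<}}
\newcommand{\rbox}{r_{\square}}

\begin{document}

\title{Ordered Ramsey numbers of grids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
The Erd\H{o}s--Szekeres theorem on monotone subsequences has multidimensional versions, due to Fishburn and Graham for real arrays and to Gir\~ao, Kronenberg and Scott for edge colorings of Cartesian products of complete graphs. In each case, the known lower bounds are single exponential and the known upper bounds are double exponential. We show that the truth depends on the dimension. In the plane, a single exponential suffices: every $N \times N$ array of distinct real numbers with $N \geq 2^{cn^4 \log^4 n}$ contains a monotone $n \times n$ subarray, and a bound of the form $2^{n^{O(1)}}$ holds for monotone grids in arbitrary colorings with a fixed number of colors. On the other hand, in every dimension $d \geq 4$ there are $16$-colorings of double-exponential size with no monotone grid of side $n$ that is monochromatic in each direction. This determines the tower height in the multidimensional Ramsey theorem for all $d \geq 4$ and at least $16$ colors.
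\end{abstract}

\section{Introduction}

An {\it ordered graph} is a graph with a linear order on its vertices. Its {\it ordered Ramsey number} $\rord(H;q)$ is the least $N$ for which every $q$-coloring of the pairs from $[N] = \{1, \dots, N\}$ has a monochromatic copy of $H$ whose vertices come in the prescribed order. The general theory of these numbers was developed by Conlon, Fox, Lee and Sudakov~\cite{CFLS17} and by Balko, Cibulka, Kr\'al and Kyn\v cl~\cite{BCKK20} (see~\cite{B25} for a survey and~\cite{GL26, L26} for recent progress).

The oldest example is the monotone path $P_n$, in which each vertex is joined to its successor. The identity $\rord(P_n;2) = (n-1)^2+1$ is the combinatorial content of the theorem of Erd\H{o}s and Szekeres~\cite{ES35} that any $(n-1)^2+1$ distinct real numbers include a monotone subsequence of length $n$. Polynomial growth persists for all ordered graphs of bounded {\it bandwidth}, that is, those in which the positions of adjacent vertices differ by at most a constant~\cite{BCKK20}.

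Much less is understood when sequences are replaced by arrays. A {\it $d$-dimensional array} is an injective function $f : [N]^d \rightarrow \mathbb{R}$. It is {\it monotone} on $X_1 \times \dots \times X_d$ if, for each $i$, it is either increasing along all lines of this set in direction $i$ or decreasing along all of them. Let $M_d(n)$ be the least $N$ such that every array is monotone on some product of $d$ sets of size $n$. In 1993, Fishburn and Graham~\cite{FG93} proved that $M_d(n)$ is finite. Their upper bound was a tower of height five already for $d = 2$. Buci\'c, Sudakov and Tran~\cite{BST23} brought it down to a double exponential for $d \leq 3$, and Gir\~ao, Kronenberg and Scott~\cite{GKS24} did so in all dimensions. In the plane, the resulting bounds are
\[n^{n/2} \leq M_2(n) \leq 2^{2^{(2+o(1))n}},\]
the lower bound coming from a random array. The basic question left open by this work is whether the growth is single or double exponential. Our first result answers it in the plane. All logarithms in this paper are to base $2$.

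\begin{theorem} \label{thm:array}
There exists a constant $c$ such that, for all $n \geq 2$,
\[M_2(n) \leq 2^{c n^4 \log^4 n}.\]
\end{theorem}

In particular, $\log \log M_2(n) = \Theta(\log n)$. As in dimension one, this is really a statement about ordered Ramsey numbers. Write $K_N^d$ for the Cartesian product of $d$ complete graphs on $[N]$. Its vertex set is $[N]^d$, and two points form an {\it edge in direction $i$} if they differ in the $i$th coordinate only.

Given ordered graphs $H_1, \dots, H_d$, an {\it $(H_1, \dots, H_d)$-grid} is specified by sets $X_i \subseteq [N]$, each identified with the vertex set of $H_i$ in the order-preserving way. Its edges in direction $i$ are those edges of $K_N^d$ in direction $i$ that lie inside $X_1 \times \dots \times X_d$ and project to an edge of $H_i$. In an edge coloring of $K_N^d$, we call a grid {\it homogeneous} if, for each $i$, all of its edges in direction $i$ have the same color. (One cannot ask for more, since edges may be colored by their direction.)

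Let $\rbox(H_1, \dots, H_d; q)$ be the least $N$ such that every $q$-coloring of $K_N^d$ contains a homogeneous $(H_1, \dots, H_d)$-grid. When all $d$ factors equal $H$, we write $\rbox^d(H;q)$, and when they all equal $P_n$, we speak of a {\it monotone grid} of side $n$. Thus $\rbox^1(H;q) = \rord(H;q)$, and coloring each edge according to whether an array increases along it gives $M_d(n) \leq \rbox^d(P_n;2)$. The multidimensional Ramsey theorem of Gir\~ao, Kronenberg and Scott~\cite{GKS24} states that
\begin{align} \label{eq:gks}
\rbox^d(K_n;q) \leq 2^{2^{C n^d}},
\end{align}
where $C$ depends only on $d$ and $q$. To our knowledge, no better tower height was known even for monotone grids in the plane, and no lower bound beyond a single exponential was known in any dimension.

Our second result shows that the planar bound does not depend on the transitivity of the order on $\mathbb{R}$. It also allows one factor to be complete and the other to have bounded bandwidth.

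\begin{theorem} \label{thm:plane}
For all $k \geq 1$ and $q \geq 2$, there exists a constant $c$ such that, for every ordered graph $H$ on $n \geq 2$ vertices with bandwidth at most $k$,
\[\rbox(K_n, H; q) \leq 2^{n^c}.\]
In particular, $\rbox^2(P_n;q) = 2^{n^{\Theta(1)}}$ for every fixed $q \geq 2$.
\end{theorem}

One might now expect a single exponential to be enough in every dimension. This is false, even for monotone grids.

\begin{theorem} \label{thm:lower}
For every $d \geq 4$, there exists a positive constant $c$ such that, for $n$ sufficiently large,
\[\rbox^d(P_n; 2^d) \geq 2^{2^{c n^{\lfloor d/2 \rfloor - 1}}}.\]
\end{theorem}

A coloring of $K_N^4$ extends to one of $K_N^d$ by ignoring the additional coordinates, so the case $d = 4$ already gives a double-exponential bound with $16$ colors in all higher dimensions. Together with~\eqref{eq:gks}, this has the following consequence.

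\begin{corollary}
Fix $d \geq 4$ and $q \geq 16$. Then both $\rbox^d(P_n;q)$ and $\rbox^d(K_n;q)$ are of the form $2^{2^{n^{\Theta(1)}}}$.
\end{corollary}

The additional colors in Theorem~\ref{thm:lower} force certain sequences to be monotone, much as they do in the four-color stepping-up construction for triples (see~\cite{GRS90}). Without them we obtain a weaker bound. It still shows that the two-color version of~\eqref{eq:gks} cannot be improved to a single exponential once $d \geq 6$.

\begin{theorem} \label{thm:two}
For every $d \geq 6$, there exists a positive constant $c$ such that, for $n$ sufficiently large,
\[\rbox^d(K_n; 2) \geq 2^{2^{c (\log n)^{\lfloor d/2 \rfloor - 1}}}.\]
\end{theorem}

These results do not settle every case. We do not determine the tower height of $\rbox^3(P_n;q)$, of $\rbox^2(K_n;q)$, or of $M_d(n)$ for $d \geq 3$.

The two planar theorems are proved in Section~\ref{sec:plane} and the two lower bounds in Section~\ref{sec:higher}. Section~\ref{sec:odds} treats lexicographic arrays and arrays in three dimensions, and Section~\ref{sec:open} collects some open problems. For sets of integers $S$ and $T$, we write $S < T$ if every element of $S$ is smaller than every element of $T$. Constants have not been optimized.

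\section{The plane} \label{sec:plane}

We refer to $\{x\} \times [N]$ as row $x$ and to $[N] \times \{y\}$ as column $y$. Both proofs begin with a pigeonhole step which goes back to Shelah's cube lemma~\cite{S88} and also underlies the earlier bounds: we fix a small set of rows and pass to the columns that treat these rows in the same way. It then remains to find $n$ columns which are suitable for $n$ of these rows at once. Dealing with the rows one after another costs a root each time, and this is the source of the second exponential.

We will instead build the set of columns by repeated doubling along a binary tree. Each doubling is suitable for only a constant fraction of the rows. However, we can arrange that all doublings at the same depth are suitable for the same rows. As only about $\log n$ depths are needed, a polynomial fraction of the rows survives.

We identify the nodes of the complete binary tree with $D$ levels with the binary words of length less than $D$. A {\it subtree with $h$ levels} is a map $\sigma$ from the words of length less than $h$ to the nodes such that $\sigma(ub)$ starts with $\sigma(u)b$ whenever $b \in \{0,1\}$ and $|u| < h-1$. If the nodes are colored, the subtree is {\it aligned} if the color of $\sigma(u)$ depends only on $|u|$. The resulting sequence of $h$ colors is its {\it pattern}.

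The following lemma is in the spirit of the Ramsey theorems for trees of Furstenberg and Weiss~\cite{FW03} and of Pach, Solymosi and Tardos~\cite{PST12}. What matters for us is that the depth is logarithmic in the number of colors.

\begin{lemma} \label{lem:aligned}
Let $L \geq 2$, $\ell \geq 1$ and $D \geq \ell^2 \log L$. Every $L$-coloring of the nodes of the complete binary tree with $D$ levels contains an aligned subtree with $\ell$ levels.
\end{lemma}

\begin{proof}
Put $D_1 = 1$ and $D_{j+1} = D_j + m_j$, where $m_j = \lfloor j \log L \rfloor + 1$. Since $D_\ell \leq \ell + \binom{\ell}{2} \log L \leq \ell^2 \log L$, it is enough to show that $D_j$ levels force an aligned subtree with $j$ levels. This is clear for $j = 1$.

Suppose that it holds for $j$, and consider a colored tree with $D_{j+1}$ levels and no aligned subtree with $j+1$ levels. For a node $v$, let $T(v)$ be the set of patterns of those aligned subtrees with $j$ levels whose nodes all start with $v$. By induction, $T(v)$ is nonempty whenever $|v| \leq m_j$.

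If $|v| < m_j$, then $T(v0)$ and $T(v1)$ are subsets of $T(v)$. They are disjoint, since two subtrees with a common pattern, one below each child of $v$, would form an aligned subtree with $j+1$ levels together with $v$. Hence one of them has size at most $|T(v)|/2$. Starting at the root and always moving to such a child, we reach a node $v$ of length $m_j$ with $|T(v)| \leq L^j 2^{-m_j} < 1$, a contradiction.
\end{proof}

Given a subtree with $\ell$ levels and any $h$ of its levels, there is a subtree with $h$ levels that uses only nodes from the chosen levels: branch at these levels and always take the bit $0$ at the others. This allows us to combine Lemma~\ref{lem:aligned} with a standard double count. In the next statement, $Z$ should be thought of as the set of rows and $A_c(v)$ as the set of rows in which the doubling at $v$ has color $c$.

\begin{lemma} \label{lem:tree}
Let $q, h \geq 2$, $0 < \alpha \leq 1/q$ and $\ell = \lceil h^2/\alpha \rceil$. Let $Z$ be a set of size $M \geq 4n\alpha^{-h}$ and let $D \geq \ell^2 M \log(q+1)$. Suppose that each node $v$ of the complete binary tree with $D$ levels is assigned disjoint sets $A_1(v), \dots, A_q(v) \subseteq Z$ of total size at least $q \alpha M$. Then there exist $c \in [q]$, a set $X \subseteq Z$ of size $n$ and a subtree with $h$ levels such that $X \subseteq A_c(v)$ for every node $v$ of the subtree.
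\end{lemma}

\begin{proof}
Color $v$ by the tuple $(A_1(v), \dots, A_q(v))$. There are at most $(q+1)^M$ such tuples, so Lemma~\ref{lem:aligned} provides an aligned subtree with $\ell$ levels. Let $(A_1^i, \dots, A_q^i)$ be the color of its $i$th level, and choose $c$ with $\sum_i |A_c^i| \geq \alpha \ell M$.

By convexity, there are at least $M \binom{\alpha \ell}{h}$ pairs $(x, I)$ such that $I$ is a set of $h$ levels and $x \in \bigcap_{i \in I} A_c^i$. Therefore, for some $I$,
\[\Big| \bigcap_{i \in I} A_c^i \Big| \geq M \binom{\alpha \ell}{h} \Big/ \binom{\ell}{h} \geq M \Big(\alpha - \frac{h}{\ell}\Big)^h \geq M \alpha^h \Big(1 - \frac{1}{h}\Big)^h \geq \frac{M \alpha^h}{4} \geq n.\]
Take $X$ inside this intersection and pass to the levels in $I$.
\end{proof}

For arrays, the tree is produced by the familiar device of cutting at a median.

\begin{lemma} \label{lem:median}
Let $S$ be a set of $2^{M+1} s$ integers which carries $M$ further linear orders. Then $S$ has subsets $S_0 < S_1$, each of size $s$, such that in each of the $M$ orders one of the two sets lies entirely before the other.
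\end{lemma}

\begin{proof}
Begin with the lower and upper halves of $S$ and consider the orders in turn. If the two current sets have size $2m$, then the first $2m$ elements of their union in the next order include at least $m$ from one of the sets. The last $2m$ elements then include at least $m$ from the other. Keeping $m$ such elements from each set separates the two sets in this order, at the price of halving them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:array}]
Let
\[h = \lceil \log(2n) \rceil, \qquad M = 4n2^h \leq 16n^2, \qquad D = \lceil 4h^4 M \log 3 \rceil, \qquad N = M^{2M} 2^{(M+1)D}.\]
Then $\log N = O(n^4 \log^4 n)$. Let $f$ be an array on $[N]^2$.

By the Erd\H{o}s--Szekeres theorem, the first $M^2$ entries of each column contain a monotone subsequence of length $M$. There are at most $2\binom{M^2}{M} \leq M^{2M}$ possibilities for its position and direction. Hence there are a set $Z$ of $M$ rows and a set $B$ of $2^{(M+1)D}$ columns such that all columns in $B$ are monotone on $Z$ in the same direction.

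Each row $x \in Z$ orders $B$ by the values $f(x,y)$. Assign the set $B$ to the empty word and apply Lemma~\ref{lem:median} repeatedly. This gives nonempty sets $S_v$, for all words $v$ of length at most $D$, such that $S_{v0} < S_{v1}$ are subsets of $S_v$ which are separated in every row of $Z$. Let $A_1(v)$ be the set of rows in $Z$ in which $S_{v0}$ comes first, and let $A_2(v) = Z \setminus A_1(v)$. Lemma~\ref{lem:tree}, with $q = 2$ and $\alpha = 1/2$, yields $c \in \{1,2\}$, a set $X \subseteq Z$ of $n$ rows and a subtree $\sigma$ with $h$ levels such that $X \subseteq A_c(\sigma(u))$ for all $u$.

For each word $u$ of length $h-1$ and each bit $b$, choose one column from $S_{\sigma(u)b}$. This gives a set $Y$ of $2^h \geq n$ columns. For any $y < y'$ in $Y$, there is a word $u$ with $y \in S_{\sigma(u)0}$ and $y' \in S_{\sigma(u)1}$. It follows that all rows in $X$ are increasing on $Y$ if $c = 1$ and decreasing on $Y$ if $c = 2$. Thus $f$ is monotone on $X \times Y$.
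\end{proof}

In an arbitrary coloring, there need not be two large sets with all edges between them of one color. We instead put a small clique between the two sets and control only the edges that meet this clique. For a single coloring, this is the argument of Conlon, Fox, Lee and Sudakov~\cite[Section 5.2]{CFLS17} for graphs with a small vertex cover, and iterating it is how Balko, Cibulka, Kr\'al and Kyn\v cl~\cite{BCKK20} handle graphs of bounded bandwidth. We need a version for many colorings at once.

\begin{lemma} \label{lem:split}
For all $k \geq 1$ and $q \geq 2$, there exist $\beta, \gamma \in (0,1]$ and an integer $R$ with the following property. Let $S$ be a set of at least $R$ integers, let $Z$ be a set of size $M$ and, for each $x \in Z$, let $\chi_x$ be a $q$-coloring of the pairs from $S$. Then there are subsets $S_0 < C < S_1$ of $S$ and disjoint subsets $A_1, \dots, A_q$ of $Z$ such that
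\begin{itemize}
\item[(i)] $|C| = k$ and $|S_0|, |S_1| \geq \gamma (q+1)^{-M} |S|$,
\item[(ii)] $|A_1| + \dots + |A_q| \geq \beta M/2$,
\item[(iii)] if $x \in A_c$, then $\chi_x$ gives color $c$ to every pair from $S_0 \cup C \cup S_1$ that meets $C$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $R$ be the $q$-color Ramsey number of $K_{k+2}$, and put $\beta = \binom{R}{k+2}^{-1}$, $\gamma = \beta/(2(k+2)^4)$ and $s = |S|$. Averaging over the $R$-subsets of $S$ shows that, in each $\chi_x$, at least a $\beta$-fraction of the $(k+2)$-subsets of $S$ are monochromatic. Consequently, at least a $\beta/2$-fraction of these subsets are monochromatic in at least $\beta M/2$ of the colorings.

To each such subset, attach the tuple $(A_1, \dots, A_q)$, where $A_c$ is the set of $x$ for which the subset is monochromatic in color $c$. Attach also the set $C$ obtained by deleting its smallest and largest elements. By the pigeonhole principle, the same tuple and the same $C$ are attached to at least
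\[\frac{\beta}{2} (q+1)^{-M} \binom{s}{k+2} \Big/ \binom{s}{k} \geq \gamma (q+1)^{-M} s^2\]
subsets. Let $S_0$ be the set of their smallest elements and $S_1$ the set of their largest elements. Then $|S_0||S_1| \geq \gamma(q+1)^{-M}s^2$, which gives (i), while (ii) and (iii) hold by construction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Take $\beta$, $\gamma$ and $R$ from Lemma~\ref{lem:split}, and let
\[\alpha = \frac{\beta}{2q}, \qquad h = \lceil \log(2n) \rceil, \qquad M = \lceil 4n\alpha^{-h} \rceil, \qquad D = \big\lceil \lceil h^2/\alpha \rceil^2 M \log(q+1) \big\rceil.\]
Let $N$ be the least integer with
\[N \geq q^{qM^2+1} R \big((q+1)^M/\gamma\big)^D.\]
Since $k$ and $q$ are fixed, $M$, $D$ and $\log N$ are all polynomial in $n$.

Consider a $q$-coloring of $K_N^2$. The $q$-color Ramsey number of $K_M$ is at most $q^{qM}$, so each column has a monochromatic $K_M$ in its first $q^{qM}$ rows. There are at most $q^{qM^2+1}$ possibilities for the position and color of this clique. We therefore find a set $Z$ of $M$ rows and a set $B$ of at least $R((q+1)^M/\gamma)^D$ columns such that all edges of $Z \times B$ in direction $1$ have the same color.

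Each row $x \in Z$ defines a coloring $\chi_x$ of the pairs from $B$. Assign $B$ to the empty word and apply Lemma~\ref{lem:split} repeatedly. For each word $v$ of length less than $D$, we obtain subsets $S_{v0} < C_v < S_{v1}$ of $S_v$ and sets $A_1(v), \dots, A_q(v)$. The lower bound on $|B|$ ensures that every $S_v$ has at least $R$ elements. By Lemma~\ref{lem:tree}, there are a color $c$, a set $X \subseteq Z$ of $n$ rows and a subtree $\sigma$ with $h$ levels such that $X \subseteq A_c(\sigma(u))$ for all $u$.

List the $2^h - 1 \geq n$ blocks $C_{\sigma(u)}$ in increasing order. If the blocks of $u$ and $u'$ are consecutive, then one of these words is a prefix of the other, as otherwise the block of their longest common prefix would lie between them. By (iii), in every row of $X$, all pairs inside a block and all pairs between consecutive blocks have color $c$.

Let $Y$ consist of the first $n$ elements in the union of the blocks. Two elements whose positions in $Y$ differ by at most $k$ lie in the same block or in consecutive blocks. Hence $X$ and $Y$ specify a homogeneous $(K_n, H)$-grid. The last assertion of the theorem follows because $\rbox^2(P_n;q) \geq M_2(n) \geq n^{n/2}$.
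\end{proof}

\section{Higher dimensions} \label{sec:higher}

The plan for the lower bounds is as follows. Every pair $a, a'$ in one coordinate will divide each of the other coordinates into $r$ classes, where $r$ is polylogarithmic in $N$. An edge lying over this pair is then described by a point of $[r]^{d-1}$, and we color it using a fixed random coloring of $[r]^{d-1}$. This random coloring has no monochromatic box with two sides much longer than $\log r$. It therefore suffices to ensure that every candidate grid has a pair which distinguishes many classes in at least two other coordinates.

To achieve this, we arrange that if $a, a'$ put $b$ and $b'$ in the same class, then $b, b'$ put $a$ and $a'$ in different classes. In the language of Shelah's cube lemma~\cite{S88, GRS90}, this asks for a coloring of $K_N^2$ with no {\it alternating rectangle}. Such colorings were studied by Conlon, Fox, Lee and Sudakov~\cite{CFLS15}. We need one with fewer colors than theirs and with some additional structure, so we construct it from scratch.

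Suppose that we are given a function $g_w : [N] \rightarrow \{0,1\}$ for each binary word $w$ of length less than $2D$. The {\it transcript} $\tau(x,y)$ of $(x,y) \in [N]^2$ is the word of length $2D$ generated as follows. Begin with the empty word. If the current word is $w$, append $g_w(x)$ when $|w|$ is even and $g_w(y)$ when $|w|$ is odd.

As for any communication protocol, the pairs whose transcript starts with a given word $w$ form a product set. Indeed, each bit of $w$ imposes a condition on just one of $x$ and $y$. We write $u \wedge v$ for the longest common prefix of two words.

\begin{lemma} \label{lem:protocol}
Let $N \geq 2$, $D = \lceil 3 \log N \rceil + 2$ and $r = 8D^3$. The functions $g_w$ may be chosen so that
\begin{itemize}
\item[(i)] two points of $[N]^2$ that differ in exactly one coordinate have different transcripts,
\item[(ii)] for $x \neq x'$, the word $\tau(x,y) \wedge \tau(x',y)$ takes at most $r$ values as $y$ varies,
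\item[(iii)] for $y \neq y'$, the word $\tau(x,y) \wedge \tau(x,y')$ takes at most $r$ values as $x$ varies.
\end{itemize}
\end{lemma}

\begin{proof}
Choose all the values $g_w(x)$ independently and uniformly at random. Consider two points that differ in exactly one coordinate. This coordinate is consulted $D$ times, each time with a new word $w$, so the two transcripts coincide with probability $2^{-D}$. There are fewer than $N^3$ such pairs of points, so (i) fails with probability at most $1/4$.

Now fix $x \neq x'$. Let $\mathcal{T}$ be the smallest set of words which contains the empty word and has the following property: if $w \in \mathcal{T}$, $|w| + 2 < 2D$ and $g_w(x) = g_w(x') = b$, then $wb0$ and $wb1$ are in $\mathcal{T}$. For any $y$, every common prefix of $\tau(x,y)$ and $\tau(x',y)$ of even length less than $2D$ belongs to $\mathcal{T}$. If (i) holds, this includes their longest common prefix.

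The set $\mathcal{T}$ is distributed as the first $D$ generations of a branching process in which each individual has two children with probability $1/2$ and none otherwise. For $y \neq y'$, the analogous set is generated from the words $0$ and $1$, so it consists of two independent copies of this process.

Let $W_j$ be the total size of the first $j$ generations of the process, put $\theta = 1/(8D^2)$, and write $\mathbb{E}\, e^{\theta W_j} = 1 + u_j$. Then $u_0 = 0$ and
\[1 + u_{j+1} = e^{\theta} \cdot \frac{1 + (1+u_j)^2}{2} = e^{\theta}\Big(1 + u_j + \frac{u_j^2}{2}\Big).\]
We claim that $u_j \leq 2j\theta$ for $j \leq D$. If this holds for some $j < D$, then $u_j^2/2 \leq \theta/4$ and $1 + u_j + u_j^2/2 \leq 4/3$. Since $e^\theta - 1 \leq 9\theta/8$, we get
\[u_{j+1} \leq u_j + \frac{\theta}{4} + \frac{9\theta}{8} \cdot \frac{4}{3} \leq u_j + 2\theta,\]
which proves the claim.

In particular, $u_D \leq 1/4$. By Markov's inequality, each of the sets above has more than $r$ elements with probability at most $(5/4)^2 e^{-\theta r} < 2e^{-D}$. There are fewer than $N^2$ of these sets and $2N^2e^{-D} < 1/2$. Hence (i), (ii) and (iii) hold simultaneously with positive probability.
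\end{proof}

Fix such functions for the rest of the section. We use the same transcripts for every pair of coordinates. For $1 \leq i < j \leq d$, set $\tau_{ij}(a,b) = \tau_{ji}(b,a) = \tau(a,b)$, so that the first argument of $\tau_{ij}$ is always regarded as lying in coordinate $i$ and the second in coordinate $j$. For $i \neq j$ and distinct $a, a' \in [N]$, let
\[w^{ij}_{aa'}(b) = \tau_{ij}(a,b) \wedge \tau_{ij}(a',b).\]
By Lemma~\ref{lem:protocol}, the function $w^{ij}_{aa'}$ takes at most $r$ values. Number these values by distinct elements of $[r]$ and let $\phi^{ij}_{aa'}(b)$ be the number of $w^{ij}_{aa'}(b)$. The numbering may depend on $i$, $j$ and the unordered pair $\{a,a'\}$.

\begin{lemma} \label{lem:rectangle}
Let $i \neq j$, $a \neq a'$ and $b \neq b'$.
\begin{itemize}
\item[(i)] $\phi^{ij}_{aa'}(b') = \phi^{ij}_{aa'}(b)$ if and only if $\tau_{ij}(a,b')$ starts with $w^{ij}_{aa'}(b)$.
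\item[(ii)] We cannot have both $\phi^{ij}_{aa'}(b) = \phi^{ij}_{aa'}(b')$ and $\phi^{ji}_{bb'}(a) = \phi^{ji}_{bb'}(a')$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w = w^{ij}_{aa'}(b)$. The transcripts $\tau_{ij}(a,b)$ and $\tau_{ij}(a',b)$ are different, so the bit following $w$ is read from coordinate $i$ and $g_w(a) \neq g_w(a')$. Suppose that $\tau_{ij}(a,b')$ starts with $w$. By the product property, so does $\tau_{ij}(a',b')$. These two transcripts differ in the next bit, so $w^{ij}_{aa'}(b') = w$. The converse is immediate, and (i) follows.

If $\phi^{ij}_{aa'}(b) = \phi^{ij}_{aa'}(b')$, then both $\tau_{ij}(a,b)$ and $\tau_{ij}(a,b')$ start with $w$ followed by the bit $g_w(a)$. Hence $w^{ji}_{bb'}(a)$ is strictly longer than $w^{ij}_{aa'}(b)$. By symmetry, the second equality in (ii) implies that it is strictly shorter.
\end{proof}

We now fix the parameters. Let $d \geq 4$ and $s = \lfloor d/2 \rfloor$, and let $t$ be an integer which is large in terms of $d$. Choose $N$ to be the largest integer for which the number $r$ in Lemma~\ref{lem:protocol} satisfies $\log r \leq t^{s-1}/(2d)$. Since $r = O(\log^3 N)$, we have
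\begin{align} \label{eq:size}
\log \log N \geq \frac{t^{s-1}}{7d}.
\end{align}

There is a function $\Gamma : [r]^{d-1} \rightarrow \{0,1\}$ which is not constant on any product of nonempty sets, at least $s$ of which have size at least $t$. To see this, it is enough to consider products with $s$ factors of size $t$ and all other factors of size $1$. There are at most $2^{d-1} r^{dt}$ of these, and a random function is constant on a given one with probability $2^{1-t^s}$. The union bound is therefore at most $2^{d - t^s/2} < 1$.

Consider an edge of $K_N^d$ in direction $i$ whose endpoints have $i$th coordinates $a < a'$ and common $j$th coordinate $b_j$ for each $j \neq i$. We define its {\it main bit} to be
\[\Gamma\Big( \big(\phi^{ij}_{aa'}(b_j)\big)_{j \neq i} \Big).\]
Given nonempty sets $X_1, \dots, X_d \subseteq [N]$, we say that a pair $a, a' \in X_i$ is {\it $j$-varied} if $\phi^{ij}_{aa'}$ takes at least $t$ values on $X_j$. As the $b_j$ range over the sets $X_j$, the argument of $\Gamma$ ranges over a product set. The choice of $\Gamma$ thus gives the following lemma.

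\begin{lemma} \label{lem:varied}
If a pair $a, a' \in X_i$ is $j$-varied for at least $s$ indices $j \neq i$, then both main bits occur among the edges of $X_1 \times \dots \times X_d$ in direction $i$ that project to this pair.
\end{lemma}

In both proofs below, we will orient each pair of coordinates according to which of the two has many varied pairs. Every tournament on $d$ vertices has a vertex of outdegree at least $\lceil (d-1)/2 \rceil = s$, and this is the reason for our choice of $s$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $t = \lfloor n/(2d) \rfloor$. We color each edge of $K_N^d$ by its main bit together with $d-1$ further bits. In the notation above, the bit associated with $j \neq i$ records whether $\tau_{ij}(a,b_j)$ precedes $\tau_{ij}(a',b_j)$ in the lexicographic order. This uses $2^d$ colors. By~\eqref{eq:size}, it suffices to show that there is no homogeneous monotone grid of side $n$.

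Suppose that $X_1, \dots, X_d$ specify such a grid. We call a pair of consecutive elements of $X_i$ a {\it gap}. Fix $i \neq j$ and $a \in X_i$. All edges of the grid in direction $j$ have the same color, so the words $\tau_{ij}(a,b)$ with $b \in X_j$ form a strictly monotone sequence in the lexicographic order. The elements $b \in X_j$ for which $\tau_{ij}(a,b)$ starts with a given word therefore form an interval of $X_j$.

By Lemma~\ref{lem:rectangle}(i), it follows that for any distinct $a, a' \in X_i$, the level sets of $\phi^{ij}_{aa'}$ in $X_j$ are intervals. In particular, if $a, a'$ is not $j$-varied, then $\phi^{ij}_{aa'}$ changes its value across at most $t-1$ gaps of $X_j$.

We claim that, for each $i \neq j$, either fewer than $2t$ gaps of $X_i$ fail to be $j$-varied or fewer than $2t$ gaps of $X_j$ fail to be $i$-varied. Otherwise, take $2t$ failing gaps on each side and consider the $4t^2$ ways of choosing one gap $a,a'$ from the first family and one gap $b,b'$ from the second. At most $2t(t-1)$ of these choices have $\phi^{ij}_{aa'}(b) \neq \phi^{ij}_{aa'}(b')$, and at most $2t(t-1)$ have $\phi^{ji}_{bb'}(a) \neq \phi^{ji}_{bb'}(a')$. Some choice therefore has equality in both, contradicting Lemma~\ref{lem:rectangle}(ii).

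By the claim, there is a tournament on $[d]$ in which $i \rightarrow j$ implies that fewer than $2t$ gaps of $X_i$ fail to be $j$-varied. Choose a vertex $i$ and $s$ of its outneighbors. The set $X_i$ has $n-1 > 2ts$ gaps, so one of them is $j$-varied for all $s$ of these outneighbors $j$. By Lemma~\ref{lem:varied}, the edges of the grid in direction $i$ do not all have the same color, a contradiction.
\end{proof}

With two colors, we can only afford the main bit, and the level sets need no longer be intervals. The next lemma shows that logarithmically many classes are nevertheless unavoidable.

\begin{lemma} \label{lem:logvaried}
Let $i \neq j$ and let $X, Y \subseteq [N]$ each have at least $2^t$ elements. Then at least one of the following holds:
\begin{itemize}
\item there is $X' \subseteq X$ with $|X'| \geq 2^{-t}|X|$ such that $\phi^{ij}_{aa'}$ takes at least $t$ values on $Y$ for all distinct $a, a' \in X'$,
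\item there is $Y' \subseteq Y$ with $|Y'| \geq 2^{-t}|Y|$ such that $\phi^{ji}_{bb'}$ takes at least $t$ values on $X$ for all distinct $b, b' \in Y'$.
\end{itemize}
\end{lemma}

\begin{proof}
For a word $w$, let $X_w$ and $Y_w$ be the sets of elements of $X$ and $Y$ which satisfy the conditions that $w$ imposes on coordinates $i$ and $j$, respectively. Thus, for $(a,b) \in X \times Y$, the transcript $\tau_{ij}(a,b)$ starts with $w$ exactly when $(a,b) \in X_w \times Y_w$. The two ways of appending a bit to $w$ partition one of $X_w$ and $Y_w$ and leave the other unchanged.

Grow a word $w$ from the empty word, always appending the bit that keeps the larger part. We say that a step {\it splits} the relevant set if both parts are nonempty. If we continued to length $2D$, both sets would become singletons, by Lemma~\ref{lem:protocol}(i). Since a split at most halves a set, each set would be split at least $t$ times.

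Stop as soon as one of the sets has been split $t$ times. By symmetry, we may assume that it is $Y$. Then $X' = X_w$ has size at least $2^{-t}|X|$.

For each of the $t$ prefixes $u$ at which $Y$ was split, let $u^*$ be the one-bit extension of $u$ that was not chosen, and pick $b_u \in Y_{u^*}$. Since $X' \subseteq X_u = X_{u^*}$, the word $w^{ij}_{aa'}(b_u)$ starts with $u^*$ for all distinct $a, a' \in X'$. None of the words $u^*$ is a prefix of another, so these $t$ words $w^{ij}_{aa'}(b_u)$ are distinct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $t = \lfloor (\log n)/d \rfloor$ and color each edge of $K_N^d$ by its main bit. Consider any sets $X_1, \dots, X_d$ of size $n \geq 2^{dt}$.

We go through the pairs $\{i,j\}$ of coordinates, maintaining a subset of each $X_i$, initially $X_i$ itself. Apply Lemma~\ref{lem:logvaried} to the current subsets of $X_i$ and $X_j$, and replace one of them by the set that the lemma provides. Orient the pair from the coordinate that was shrunk to the other one. Each coordinate is shrunk at most $d-1$ times, so all current subsets always have at least $2^t \geq 2$ elements.

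At the end, if $i \rightarrow j$, then every pair in the final subset of $X_i$ is $j$-varied with respect to the original set $X_j$. Some $i$ has at least $s$ outneighbors, so Lemma~\ref{lem:varied} shows that both colors occur in direction $i$. Hence there is no homogeneous $(K_n, \dots, K_n)$-grid, and the theorem follows from~\eqref{eq:size}.
\end{proof}

\section{Odds and ends} \label{sec:odds}

\subsection{Lexicographic arrays}

A two-dimensional array is {\it lexicographic} if its entries increase in the lexicographic order of their positions, possibly after reversing one or both axes and exchanging the two coordinates. Let $L_2(n)$ be the least $N$ such that every $N \times N$ array has a lexicographic $n \times n$ subarray. Fishburn and Graham~\cite{FG93} proved that every monotone $2n^2 \times 2n^2$ array has such a subarray (see also~\cite{BST23}). Therefore $M_2(n) \leq L_2(n) \leq M_2(2n^2)$, and Theorem~\ref{thm:array} determines the tower height here as well.

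\begin{corollary}
There exists a constant $c$ such that $L_2(n) \leq 2^{c n^8 \log^4 n}$ for all $n \geq 2$.
\end{corollary}

\subsection{Arrays in three dimensions}

The method of Section~\ref{sec:plane} does not remove the second exponential when $d = 3$. The rows are then replaced by the cells of a planar grid, and a dense set of cells in a grid of polynomial size need not contain an $n \times n$ subgrid. It does, however, improve the bound $M_3(n) \leq 2^{2^{O(n^2)}}$ from~\cite{BST23, GKS24}.

\begin{proposition}
There exists a constant $c$ such that $M_3(n) \leq 2^{2^{c n \log n}}$ for all $n \geq 2$.
\end{proposition}

\begin{proof}
Let $h = \lceil \log(2n) \rceil$, $L = 4^h$ and $M = n(2L)^n$, so that $\log M = O(n \log n)$. We show that some $N = 2^{M^{O(1)}}$ suffices.

By Theorem~\ref{thm:array}, each slice with a fixed third coordinate has a monotone $M \times M$ subarray within its first $2^{M^{O(1)}}$ rows and columns. There are $2^{M^{O(1)}}$ possibilities for its position and directions. Hence there are sets $Z_1, Z_2$ of size $M$ and a set $B$ of at least $N/2^{M^{O(1)}}$ slices, all of which are monotone on $Z_1 \times Z_2$ in the same directions.

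Each of the $M^2$ cells of $Z_1 \times Z_2$ defines a linear order on $B$. Use Lemma~\ref{lem:median} to build a binary tree of subsets of $B$ with $4h^2M^2$ levels, and color each node by the set of cells in which its first child comes first. By Lemma~\ref{lem:aligned}, there is an aligned subtree with $2h$ levels. Each cell now receives one of $L$ sign sequences, with one sign for each level of this subtree.

Some sign sequence occurs on at least a $1/L$-fraction of the cells. By the double count in the proof of Lemma~\ref{lem:tree}, there is a set $X_2 \subseteq Z_2$ of size $n$ such that at least $M(1/L - n/M)^n \geq M(2L)^{-n} = n$ elements of $Z_1$ have this sign sequence throughout $X_2$. Let $X_1$ consist of $n$ such elements.

At least $h$ of the $2h$ signs in the sequence are equal. Pass to the corresponding levels and choose slices as in the proof of Theorem~\ref{thm:array}. We obtain a set $X_3$ of $2^h \geq n$ slices such that the array is monotone on $X_1 \times X_2 \times X_3$.
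\end{proof}

\section{Open problems} \label{sec:open}

Theorem~\ref{thm:array} places $\log M_2(n)$ between $\Omega(n \log n)$ and $O(n^4 \log^4 n)$. We suspect that the random array is nearly optimal.

\begin{problem}
Is $M_2(n) = 2^{n^{1+o(1)}}$?
\end{problem}

For monotone grids with many colors, the growth is single exponential when $d = 2$ and double exponential when $d \geq 4$. Our construction fails for $d = 3$ because the tournament on the three coordinates may be a directed triangle.

\begin{problem}
Is there a $q$ for which $\rbox^3(P_n;q)$ is double exponential in a power of $n$?
\end{problem}

The main bit in Section~\ref{sec:higher} does not come from a linear order on each line, so Theorems~\ref{thm:lower} and~\ref{thm:two} say nothing about arrays.

\begin{problem}
Is $M_d(n) \leq 2^{n^{O(1)}}$ for every fixed $d$?
\end{problem}

The two-color bound in Theorem~\ref{thm:two} is far smaller than the bound in Theorem~\ref{thm:lower}. This may reflect a real difference between two colors and many.

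\begin{problem}
Is there a $d$ for which $\rbox^d(K_n;2)$ is double exponential in a power of $n$?
\end{problem}

Finally, the proof of Theorem~\ref{thm:plane} uses the bandwidth of $H$ to join two copies of a structure at the cost of a constant fraction of the rows. We do not know how to do this for cliques.

\begin{problem}
Is $\rbox^2(K_n;q) \leq 2^{n^{O(1)}}$ for every fixed $q$?
\end{problem}

\end{document}
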